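\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Dec}{\mathrm{Dec}}
\allowdisplaybreaks

\begin{document}
\title{Private Information Retrieval with Logarithmic Upload}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A user wants one of $K$ messages that are replicated at $N$ non-communicating databases, and no database may learn which one. The capacity of this problem, found by Sun and Jafar, ignores the length of the queries. We study what is possible when the queries are short. For every $\epsilon>0$ we construct a perfectly private scheme for two databases that uploads $O(\log K)$ bits and downloads $O(K^\epsilon)$ bits per message bit. The upload is optimal up to a constant factor. The classical schemes with logarithmic upload download $K^{1/N+\epsilon}$ bits. It follows that two databases suffice for doubly efficient retrieval without any computational assumption: after polynomial time preprocessing, a bit is retrieved in time $O(K^\epsilon)$. We also determine the upload constrained capacity for short messages. If the message length is unbounded but $o(\log K)$, and the upload is limited to $K^\delta$ bits for any fixed $0<\delta<1$, then the capacity tends to $1-2/N$, whereas the unconstrained limit is $1-1/N$.
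\end{abstract}

\section{Introduction}
Fetching a record from a remote store is cheap when privacy is of no concern. The user sends an address of $\log K$ bits, the store reads one of its $K$ records, and that record is returned. Private information retrieval (PIR), introduced by Chor, Goldreich, Kushilevitz and Sudan \cite{CKGS}, asks how much of this efficiency survives when the address must remain secret. Three costs are involved: the upload, the download, and the work of the databases. Information theory has concentrated on the download, and computer science on the total communication and the work.

In PIR, each of $N$ databases holds the messages $W_1,\dots,W_K$. The user sends one query to each database and recovers $W_\theta$ from the answers, while every single query is independent of $\theta$. In the simplest scheme \cite{CKGS}, the user sends a random subset of $[K]$ to one database, and the same subset with the membership of $\theta$ flipped to another. Each database returns the sum of the listed messages. The download is only twice the message length, but a query has $K$ bits and a database reads half of its contents.

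Sun and Jafar \cite{SJ} proved that the best ratio of message length to download is $(1+1/N+\cdots+1/N^{K-1})^{-1}$. As $K$ grows this tends to $1-1/N$, the rate of \cite{SRR}. They also showed by an example that limiting the number of possible queries can lower the capacity, and they asked for the \emph{upload constrained capacity} and for the effect of limited message size. Tian, Sun and Chen \cite{TSC} showed, for a broad class of codes, that meeting the capacity exactly requires upload linear in $K$. Fosli, Ishai, Kolobov and Wootters \cite{FIKW} achieve rate $1-j/N$ with upload $O(K^{1/j})$ for $j<N$.

The smallest useful upload is of order $\log K$, and this case also governs the work of the databases. With $O(\log K)$ bit queries, a database can tabulate all its answers in polynomial space and then serve a query by one lookup. Beimel, Ishai and Malkin \cite{BIM} introduced PIR with preprocessing and obtained, for constant $N$, polynomial storage with work and download $K^{1/N+\epsilon}$ (see also \cite{DIO,BIK}). Later work improved the storage \cite{HR} or the behavior for a growing number of databases \cite{GLMDS,LLFMP}. Under a lattice assumption, Lin, Mook and Wichs \cite{LMW} obtained polylogarithmic work with a single database. The natural question for information theoretic privacy is whether a \emph{fixed} number of databases with polynomial storage can reach work $K^\epsilon$ for \emph{every} $\epsilon>0$.\footnote{A recent preprint \cite{HR2} approaches doubly efficient PIR through modular forms. We have not compared its parameters with ours, and we do not use it.}

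Small total communication does not answer this question by itself. The matching vector schemes \cite{Yek,Efr,DG,GKS,GR} communicate $K^{o(1)}$ bits. Ball, Podolskii and Prior \cite{BPP} recently reached $2^{O((\log\log K)^2)}$ bits with two databases. All these schemes have superlogarithmic queries, so their tables of answers have superpolynomial size.

We answer the question affirmatively with two databases. Our scheme builds on the degree reduction method of \cite{BPP}. Each stage of that method uploads one symbol for every pair formed by an index bit and a secret bit, so even one stage costs $\Omega(\log^2K)$ bits. We instead spread the secret over the index bits with an error correcting code, and have a database evaluate the decoder on noisy copies of the code symbols. A stage then multiplies the upload by a constant. The same construction, with a matching converse, gives the upload constrained capacity for short messages.

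Section \ref{sec:model} defines the model and Section \ref{sec:main} states the results. Section \ref{sec:ach} constructs the scheme with logarithmic upload. Sections \ref{sec:ach2} and \ref{sec:con} prove the capacity result. Section \ref{sec:disc} discusses what remains open, and Section \ref{sec:conc} concludes.

{\it Notation: We write $[Z]=\{1,\dots,Z\}$ and $W_{1:\theta}=(W_1,\dots,W_\theta)$. Logarithms are to base $2$, and $\one[\cdot]$ is an indicator. For sign vectors $u,u'$, the coordinatewise product is $u\circ u'$, and $u_A=\prod_{i\in A}u_i$. Over a field of odd characteristic, every function of a sign vector $u$ is a unique linear combination of the monomials $u_A$. We call the function $d$-high if only monomials with $|A|>d$ occur.}

\section{Problem Statement}\label{sec:model}
The messages $W_1,\dots,W_K$ are independent and uniform on $\{0,1\}^L$, and each of the $N$ databases stores all of them. From the desired index $\theta\in[K]$ and private randomness that is independent of the messages, the user forms queries $Q_1^{[\theta]},\dots,Q_N^{[\theta]}\in\{0,1\}^U$. We call $U$ the \emph{upload}. Database $n$ returns an answer $A_n(Q_n^{[\theta]},W_{1:K})\in\{0,1\}^{\ell_n}$, where $A_n$ is a deterministic function. There are two requirements.
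\begin{description}
\item[{[Correctness]}] The user always recovers $W_\theta$ from $\theta$, the private randomness and the answers.
\item[{[Privacy]}] For each $n$, the distribution of $Q_n^{[\theta]}$ does not depend on $\theta$.
\end{description}
The \emph{download} is $D=\ell_1+\cdots+\ell_N$ and the \emph{rate} is $R=L/D$. The \emph{upload constrained capacity} $C(K,N,L,U)$ is the largest rate of a scheme with these parameters. This is the zero-error model of \cite{SJ} with queries and answers of fixed length. Schemes need not be linear.

\section{Main Results: Retrieval with Short Queries}\label{sec:main}
\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for all integers $K\ge2$, $L\ge1$ and $\lambda\ge2$, there is a PIR scheme for $N=2$ databases with
\begin{equation}
U\le 2^{c\log^2\lambda}\,\log K,\qquad \frac DL\le 2^{c\log^3\lambda}\,K^{\log(e\lambda)/\lambda}.
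\end{equation}
In particular, for every fixed $\epsilon>0$, upload $O(\log K)$ and download $O(K^\epsilon L)$ are achievable together.
\end{theorem}

\begin{corollary}[Doubly efficient PIR]\label{cor:de}
For every fixed $\epsilon>0$ there is a perfectly correct and perfectly private scheme for two databases and $K$ one-bit messages with the following property. After deterministic preprocessing in time and space polynomial in $K$, each retrieval uploads $O(\log K)$ bits and takes time $O(K^\epsilon)$ for the user and for each database, given random access to the stored data. Retrievals do not modify the stored data, and the user keeps no state between them.
\end{corollary}

\begin{theorem}\label{thm:cap}
Fix $N\ge2$ and $0<\delta<1$. If $L=L(K)$ satisfies $L\to\infty$ and $L=o(\log K)$, then
\begin{equation}
\lim_{K\to\infty}C\big(K,N,L,\lfloor K^\delta\rfloor\big)=1-\frac2N .
\end{equation}
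\end{theorem}

We add some remarks on these statements.
\begin{enumerate}
\item The upload in Theorem \ref{thm:main} has the optimal order. The answers to all possible queries determine all messages, so $2^UD\ge KL$. Download $K^\epsilon L$ therefore requires $U\ge(1-\epsilon)\log K$.
\item Letting $\lambda$ grow slowly shows that any upload budget $U$ with $U/\log K\to\infty$ allows download $K^{o(1)}L$.
\item Both queries in our scheme are uniform on the same set. The two tables of answers therefore form a two-query locally decodable code \cite{KT} for $K$ bits, with \emph{polynomial length} and symbols of $O(K^\epsilon)$ bits. If a fraction $\beta$ of the symbols is corrupted, decoding fails with probability at most $2\beta$.
\item The limit in Theorem \ref{thm:cap} does not depend on $\delta$. For $N\ge3$ and $\delta>1/2$ its achievability follows from \cite{FIKW}. The rates of \cite{FIKW} decrease as $\delta$ decreases, and the theorem shows that this loss is unnecessary.
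\item The constants in our proof are very large and have not been optimized. The results are asymptotic.
\end{enumerate}

\section{Theorem \ref{thm:main}: Achievability}\label{sec:ach}
Identify the indices $\theta$ with distinct vectors $x\in\{\pm1\}^v$, where $2^v\ge K$. Taking one symbol from every message gives a function $f:\{\pm1\}^v\to\F_p$, set to zero at unused points. Here $p$ is an odd prime, chosen below. The user wants $f(x)$.

The user draws a uniform $\alpha\in\{\pm1\}^v$, sends $u=x\circ\alpha$ to the first database (DB1), and sends $\alpha$ to the second (DB2). Writing $f(x)=\sum_Tf_Tx_T$, we have
\begin{equation}\label{eq:start}
f(x)=\sum_{T\subseteq[v]}(f_T\alpha_T)\,u_T .
\end{equation}
This is a polynomial in $u$ whose coefficients are known to DB2. If its degree were at most $v/\lambda$, DB2 could send all the coefficients. Following \cite{BPP}, we give DB1 additional uniformly distributed symbols. From them it computes one field element whose subtraction lowers the degree.

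\subsection{Two Small Examples}
\subsubsection{Example 1: One secret bit}
Consider a term $\gamma u_1u_2u_3$, where the bit $\gamma\in\{0,1\}$ is known to DB2 and must be kept from DB1. The user sends uniform pads $B_1,B_2,B_3\in\F_p$ to DB2, and sends $Y_i=B_i+u_i\gamma$ to DB1. Thus DB1 holds three noisy copies $y_i=u_iY_i=\gamma+u_iB_i$. It evaluates the majority polynomial,
\[
y_1y_2+y_1y_3+y_2y_3-2y_1y_2y_3=\gamma+(1-2\gamma)\sum_{i<j}B_iB_ju_iu_j-2B_1B_2B_3u_1u_2u_3 .
\]
No error term involves a single copy, because one wrong vote cannot change a majority. After multiplying by $u_1u_2u_3$, DB1 has $\gamma u_1u_2u_3$ plus a polynomial of degree one in $u$ whose coefficients DB2 knows. This is a toy case of the mechanism of \cite{BPP}.

\subsubsection{Example 2: Four secret bits}
Now consider $h(\gamma)u_1\cdots u_7$, where $\gamma\in\{0,1\}^4$ and $h$ is arbitrary. Masking every product of a sign and a secret bit would take $28$ symbols. Instead, encode $\gamma$ into a Hamming codeword $g\in\{0,1\}^7$ and send only the seven symbols $Y_i=B_i+u_ig_i$. Let $P$ be the multilinear polynomial over $\F_p$ that, on binary inputs, decodes the Hamming code and applies $h$. Flipping one bit of $g$ does not change $P$, so all first derivatives of $P$ vanish at $g$. Therefore $P(u_1Y_1,\dots,u_7Y_7)-h(\gamma)$ is $1$-high, and the degree drops from seven to five.

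With a long code of constant rate and constant relative distance, the degree drops by a constant factor. One obstacle remains. The new coefficients depend on the pads, so the pads join the secret, which soon has many more bits than a monomial has signs. We therefore let a small group of signs carry a long code symbol.

\subsection{Formal Description of the Scheme}
Given $\lambda\ge2$, set
\begin{equation}\label{eq:par}
d=\lceil2^{18}\log^2\lambda\rceil,\qquad w=200d,\qquad b=2\lambda w,\qquad S=\lceil1600\ln\lambda\rceil .
\end{equation}
Let $v=kb$ be the least multiple of $b$ with $2^v\ge K$. Then $v\le\log K+b$ and $v/\lambda=2wk$. Partition $[v]$ into $k$ \emph{blocks} of size $b$, and let $j(i)\in[k]$ be the block that contains $i$. A \emph{window} is a set of $w$ coordinates inside one block.

\subsubsection{Estimating one code symbol}
The first lemma is a form of the correlation lemma of \cite{BPP}, which adapts a construction of Sherstov \cite{She}. We give their argument with our parameters, since we need the prime to depend only on $d$.

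\begin{lemma}\label{lem:mu}
There are a prime $p$ with $2^w<p<2^{2w}$, a linear form $z(\xi)=\sum_{i=1}^wz_i\xi_i$ over $\F_p$, and a function $\mu:\{\pm1\}^w\to\F_p$ supported on points with $z(\xi)\ne0$, such that, summing over the support of $\mu$,
\begin{equation}\label{eq:mu}
\sum_\xi\mu(\xi)=1,\qquad \sum_\xi\mu(\xi)\,\xi_A\,z(\xi)^{-e}=0\quad\text{for }|A|\le d,\ \ d<e<2^d .
\end{equation}
\end{lemma}

\begin{proof}
Put $w'=w/2=100d$ and $\Delta=2^d-1$. Let $\zeta$ be a primitive complex $2^d$-th root of unity.

\emph{Step 1: Weights.} Choose $\omega_1,\dots,\omega_{w'}$ independently and uniformly from $\{0,\dots,\Delta\}$. For $t\in[\Delta]$, the number $\zeta^{t\omega_i}$ is uniform on a group containing $-1$, so its real part is nonpositive with probability at least $1/2$. By Hoeffding's inequality, this holds for fewer than $w'/3$ indices $i$ with probability at most $\exp(-w'/18)<2^{-d}$. Fix $\omega$ such that every $t\in[\Delta]$ has at least $w'/3$ such indices.

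\emph{Step 2: Residue classes.} For $0\le r\le\Delta$ let $\mathcal X_r=\{X\in\{0,1\}^{w'}:\omega\cdot X\equiv r\bmod 2^d\}$. Write $\chi_A(X)=(-1)^{\sum_{i\in A}X_i}$. Then
\[
2^{d-w'}\sum_{X\in\mathcal X_r}\chi_A(X)=\sum_{t=0}^{\Delta}\zeta^{-tr}\prod_{i\in A}\frac{1-\zeta^{t\omega_i}}2\prod_{i\notin A}\frac{1+\zeta^{t\omega_i}}2 .
\]
The term $t=0$ equals $\one[A=\emptyset]$. If $|A|\le2d$, every other term has at least $w'/3-2d\ge30d$ factors of modulus at most $2^{-1/2}$. These terms together have modulus at most $2^{-14d}$.

Let $G_r$ be the integer Gram matrix of the functions $\chi_A$, $|A|\le d$, on $\mathcal X_r$. It has at most $2^{9d}$ rows. The matrix $2^{d-w'}G_r$ differs from the identity by a matrix with absolute row sums at most $2^{-5d}$, so $\det G_r\neq0$. Hadamard's inequality gives $\det G_r\le2^{w'2^{9d}}$. Hence at most $w'2^{10d}<2^w$ primes divide any of these determinants. By Chebyshev's bound there are more than $2^{w+1}$ primes below $2^{2w}$. Choose $p\in(2^w,2^{2w})$ dividing none of the determinants.

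From now on we work in $\F_p$. Since $G_r$ is invertible, there is $\mu'_r:\mathcal X_r\to\F_p$ with $\sum_X\mu'_r(X)\chi_A(X)=\one[A=\emptyset]$ for all $|A|\le d$. Thus the $\mu'_r$-weighted sum of any fixed polynomial of degree at most $d$ in $X$ is independent of $r$.

\emph{Step 3: Level sets.} For $X\in\mathcal X_r$, the integer $a=(\omega\cdot X-r)/2^d$ lies in $[0,w')$. Define $\mu_r(X,X')=\mu'_r(X)/\binom{w'}{a}$ for each $X'\in\{0,1\}^{w'}$ of Hamming weight $a$, and let $\mu_r$ be zero elsewhere. Its total weight is $1$. The average of a product of $i$ distinct coordinates over the vectors of weight $a$ is $\binom ai/\binom{w'}i$, a polynomial of degree $i$ in $a$. So averaging a polynomial $\Phi(X,X')$ of degree at most $d$ over $X'$ gives a polynomial of total degree at most $d$ in $(X,r)$. By Step 2, $\sum\mu_r(X,X')\Phi(X,X')$ is a polynomial in $r$ of degree at most $d$.

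Identify $(X,X')$ with the sign vector $\xi=\one-2(X,X')$, and define
\[
z(\xi)=\sum_{i\le w'}\omega_i\xi_i-2^d\sum_{i>w'}\xi_i .
\]
On the support of $\mu_r$ this equals $Z(r)=\sum_i\omega_i-2^dw'-2r$. As an integer, $Z(r)$ is negative and $|Z(r)|\le2^d(w'+2)<p$. Hence it is nonzero in $\F_p$.

\emph{Step 4: A finite difference.} Since $\Delta<p$, we may set
\[
\mu=\frac1{2^\Delta\Delta!}\sum_{r=0}^\Delta(-1)^r\binom\Delta rZ(r)^\Delta\,\mu_r .
\]
For a polynomial $P$ of degree at most $\Delta$, the sum $\sum_r(-1)^r\binom\Delta rP(r)$ is $(-1)^\Delta\Delta!$ times the coefficient of $r^\Delta$. Taking $P(r)=Z(r)^\Delta$ gives the first identity in (\ref{eq:mu}). For the second, take $P(r)=Z(r)^{\Delta-e}\sum_\xi\mu_r(\xi)\xi_A$, whose degree is at most $\Delta-e+d<\Delta$.
\end{proof}

Fix $p$, $z$ and $\mu$. The next lemma lets DB1 assign a weight to every candidate value of a secret symbol.

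\begin{lemma}\label{lem:window}
Suppose $(2d+1)m<2^d$. There are functions $\kappa_a:\{\pm1\}^w\times(\F_p^m)^w\to\F_p$, one for each $a\in\{0,1\}^m$, with the following properties.
\begin{enumerate}
\item $\sum_a\kappa_a(u,Y)=1$ for all $u$ and $Y$.
\item Fix $g\in\{0,1\}^m$ and $B_1,\dots,B_w\in\F_p^m$, and substitute $Y_i=B_i+u_ig$. Then $\kappa_a(u,Y)-\one[a=g]$ is a $d$-high function of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi(y)=\sum_{i=d+1}^{2d+1}\binom{2d+1}{i}y^i(1-y)^{2d+1-i}$. Then $y^{d+1}$ divides $\varphi(y)$, and $(1-y)^{d+1}$ divides $1-\varphi(y)$. Define
\[
H_a(y_1,\dots,y_m)=\prod_{l:\,a_l=1}\varphi(y_l)\prod_{l:\,a_l=0}\big(1-\varphi(y_l)\big).
\]
These polynomials sum to $1$ and have degree less than $2^d$. By the divisibility properties of $\varphi$,
\[
H_a(g+\eta)=\one[a=g]+\sum_{d<e<2^d}H_{a,g,e}(\eta),
\]
where $H_{a,g,e}$ is homogeneous of degree $e$. Set
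\[
\kappa_a(u,Y)=\sum_\xi\mu(\xi)\,H_a\Big(z(\xi)^{-1}\sum_iz_i\xi_iu_iY_i\Big).
\]
Property 1 follows from $\sum_\xi\mu(\xi)=1$.

For Property 2, put $\beta(\sigma)=\sum_iz_i\sigma_iB_i$ for $\sigma\in\{\pm1\}^w$. After the substitution, the argument of $H_a$ is $g+z(\xi)^{-1}\beta(\xi\circ u)$. Expand $H_{a,g,e}(\beta(\sigma))=\sum_Ah_{e,A}\sigma_A$, where the coefficients depend only on $a$, $g$ and $B$. Then
\[
\kappa_a(u,Y)-\one[a=g]=\sum_Au_A\sum_{d<e<2^d}h_{e,A}\sum_\xi\mu(\xi)\,\xi_A\,z(\xi)^{-e}.
\]
By (\ref{eq:mu}), the terms with $|A|\le d$ vanish.
\end{proof}

\subsubsection{Spreading the secret with a code}
We use a code that meets the Gilbert--Varshamov bound.

\begin{lemma}\label{lem:code}
Let $\nu$ be a positive integer and $m=4\lambda(\nu+1)$. There is an $\F_2$-linear map $E=(E_1,\dots,E_k):\{0,1\}^{k\nu}\to(\{0,1\}^m)^k$ such that, for $\gamma\ne\gamma'$, fewer than $k/(4\lambda)$ indices $j$ satisfy $E_j(\gamma)=E_j(\gamma')$. It can be found in time $2^{O(km)}$.
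\end{lemma}

\begin{proof}
Call a vector of $(\F_2^m)^k$ bad if at least $k/(4\lambda)$ of its symbols are zero. There are at most $2^k2^{m(k-k/(4\lambda))}=2^{km-k\nu}$ bad vectors. Choose basis vectors one at a time, each outside the sum of the current span and the bad set. While the span has dimension less than $k\nu$, this excludes at most half of all vectors. The final span contains no nonzero bad vector.
\end{proof}

The following lemma is the central step. It gives DB1 an estimate of an arbitrary function of the whole secret, although each sign is multiplied by only one code symbol. The bits of a code symbol are read as the elements $0,1$ of $\F_p$.

\begin{lemma}\label{lem:stage}
Let $\nu,m,E$ be as in Lemma \ref{lem:code}, with $(2d+1)m<2^d$. Let $T\subseteq[v]$ satisfy $|T|>v/\lambda$, and let $h:\{0,1\}^{k\nu}\to\F_p$ be arbitrary. There are functions $\widehat h(u,Y)$ and $e_A(\gamma,B)$ such that, for all $u\in\{\pm1\}^v$, $\gamma\in\{0,1\}^{k\nu}$ and $B\in(\F_p^m)^v$, the substitution $Y_i=B_i+u_iE_{j(i)}(\gamma)$ gives
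\begin{equation}\label{eq:stage}
\widehat h(u,Y)=h(\gamma)+\sum_{A\subseteq T,\ |A|>|T|/1600}e_A(\gamma,B)\,u_A .
\end{equation}
\end{lemma}

\begin{proof}
Choose as many disjoint windows $I_1,\dots,I_t\subseteq T$ as possible. Fewer than $w$ elements of $T$ remain in each block. Since $|T|>2wk$,
\begin{equation}\label{eq:t}
t>\frac{|T|}w-k>\frac{|T|}{2w}>k .
\end{equation}
Let $g_l(\gamma)$ be the symbol of $E(\gamma)$ that belongs to the block containing $I_l$, and put $g(\gamma)=(g_1(\gamma),\dots,g_t(\gamma))$. A block contains at most $2\lambda$ of the windows. So for $\gamma\ne\gamma'$, the words $g(\gamma)$ and $g(\gamma')$ agree in fewer than $2\lambda\cdot k/(4\lambda)<t/2$ positions. The nearest codeword decoder
\[
\Dec:(\{0,1\}^m)^t\to\{0,1\}^{k\nu},
\]
with ties broken by a fixed rule, therefore returns $\gamma$ on every word within distance $t/4$ of $g(\gamma)$.

Let $\kappa^{(l)}_a$ be the function of Lemma \ref{lem:window}, applied to the $u_i$ and $Y_i$ with $i\in I_l$. Define
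\begin{equation}\label{eq:hhat}
\widehat h(u,Y)=\sum_{a_1,\dots,a_t\in\{0,1\}^m}h\big(\Dec(a_1,\dots,a_t)\big)\prod_{l=1}^t\kappa^{(l)}_{a_l}.
\end{equation}
Fix $\gamma$ and $B$, and make the substitution. By Lemma \ref{lem:window},
\[
\kappa^{(l)}_a=\one[a=g_l(\gamma)]+\varepsilon^{(l)}_a,\qquad \sum_a\varepsilon^{(l)}_a=0,
\]
where $\varepsilon_a^{(l)}$ is a $d$-high function of the signs in $I_l$. Expanding the product in (\ref{eq:hhat}) gives $\widehat h=\sum_{J\subseteq[t]}\Sigma_J$, where
\[
\Sigma_J=\sum_{a:\ a_l=g_l(\gamma)\text{ for all }l\notin J}h\big(\Dec(a)\big)\prod_{l\in J}\varepsilon^{(l)}_{a_l}.
\]
There are three cases.
\begin{enumerate}
\item If $J=\emptyset$, then $\Sigma_J=h(\gamma)$.
\item If $0<|J|\le t/4$, every word $a$ in the sum decodes to $\gamma$. Hence $\Sigma_J=h(\gamma)\prod_{l\in J}\big(\sum_{a_l}\varepsilon^{(l)}_{a_l}\big)=0$.
\item If $|J|>t/4$, each summand is a multiple of a product of $|J|$ functions that are $d$-high and depend on disjoint subsets of $T$. By (\ref{eq:t}), every monomial $u_A$ in $\Sigma_J$ has $A\subseteq T$ and $|A|>dt/4>d|T|/(8w)=|T|/1600$.
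\end{enumerate}
The coefficients of these monomials depend only on $\gamma$ and $B$, which proves (\ref{eq:stage}).
\end{proof}

\subsubsection{The queries}
Define $\nu_0=b$ and, for $s\in[S]$,
\begin{equation}\label{eq:nu}
m_s=4\lambda(\nu_{s-1}+1),\qquad \nu_s=\nu_{s-1}+2wb\,m_s .
\end{equation}
Let $E^{(s)}$ be the code of Lemma \ref{lem:code} for $\nu=\nu_{s-1}$. The codes are public and depend only on $K$ and $\lambda$. A sign is written with one bit and an element of $\F_p$ with $2w$ bits. On input $x$, the user proceeds as follows.
\begin{enumerate}
\item Draw $\alpha\in\{\pm1\}^v$ uniformly and set $u=x\circ\alpha$. Let $\gamma^{(0)}$ be the $k\nu_0$ bits of $\alpha$.
\item For $s=1,\dots,S$, draw fresh uniform pads $B^{(s)}\in(\F_p^{m_s})^v$ and set
\begin{equation}\label{eq:Y}
Y^{(s)}_i=B^{(s)}_i+u_i\,E^{(s)}_{j(i)}\big(\gamma^{(s-1)}\big),\qquad i\in[v].
\end{equation}
Let $\gamma^{(s)}$ be $\gamma^{(s-1)}$ followed by the bits of $B^{(s)}$. Its length is $k\nu_s$.
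\item Send $\tau=(u,Y^{(1)},\dots,Y^{(S)})$ to DB1 and $\rho=(\alpha,B^{(1)},\dots,B^{(S)})$ to DB2.
\end{enumerate}
The stages only organize the user's computation. There is a single round of communication.

\subsection{Correctness, Privacy and Cost}
We first check that the code symbols remain short enough for Lemma \ref{lem:stage}.

\begin{lemma}\label{lem:size}
We have $\nu_S\le b^{3S+1}$ and $b^{3S+2}<2^d$. In particular, $(2d+1)m_s<2^d$ for all $s\in[S]$.
\end{lemma}

\begin{proof}
Since $m_s\le8\lambda\nu_{s-1}$, we have $\nu_s\le(1+8b^2)\nu_{s-1}\le b^3\nu_{s-1}$. This gives the first bound. By (\ref{eq:par}), $3S+2\le3400\log\lambda$ and $\log b=\log(400\lambda d)\le31\log\lambda$. Their product is less than $2^{18}\log^2\lambda\le d$, which gives the second bound. Finally, $m_s\le\nu_S$ and $2d+1\le b$.
\end{proof}

\begin{lemma}\label{lem:identity}
For every $f:\{\pm1\}^v\to\F_p$ there are $\F_p$-valued functions $F_f$ and $c_{f,T}$ such that, for every $x$ and every choice of the user's randomness,
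\begin{equation}\label{eq:identity}
f(x)=F_f(\tau)+\sum_{|T|\le v/\lambda}c_{f,T}(\rho)\,u_T .
\end{equation}
\end{lemma}

\begin{proof}
Regard $u$ and $\rho$ as free variables, with $x=u\circ\alpha$ and with $Y^{(s)}$ given by (\ref{eq:Y}). Note that each $\gamma^{(s)}$ is a function of $\rho$ alone. Put $v_s=\max\{v/\lambda,\,(1-1/1600)^sv\}$. We show by induction on $s$ that there is an identity
\begin{equation}\label{eq:ind}
f(x)=F^{(s)}\big(u,Y^{(1)},\dots,Y^{(s)}\big)+\sum_{|T|\le v_s}c^{(s)}_T\big(\gamma^{(s)}\big)\,u_T .
\end{equation}
For $s=0$ this is (\ref{eq:start}), with $F^{(0)}=0$.

Assume (\ref{eq:ind}) for $s-1$. Keep the terms with $|T|\le v/\lambda$. For each other term, apply Lemma \ref{lem:stage} with the code $E^{(s)}$ and $h=c_T^{(s-1)}$, extended by zero to bit strings that do not occur as $\gamma^{(s-1)}$. Lemma \ref{lem:size} allows this. Multiplying (\ref{eq:stage}) by $u_T$ gives
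\[
c_T^{(s-1)}\big(\gamma^{(s-1)}\big)u_T=u_T\,\widehat h\big(u,Y^{(s)}\big)-\sum_{A\subseteq T,\ |A|>|T|/1600}e_A\big(\gamma^{(s-1)},B^{(s)}\big)\,u_{T\setminus A}.
\]
Add the first term on the right to $F^{(s-1)}$. The other terms have degree at most $v_s$, and their coefficients are functions of $\gamma^{(s)}$. This proves (\ref{eq:ind}) for $s$. Finally, $v_S=v/\lambda$ by the choice of $S$.
\end{proof}

DB1 answers with $F_f(\tau)$, and DB2 answers with the vector $c_f(\rho)=(c_{f,T}(\rho))_{|T|\le v/\lambda}$. The user knows $u$ and decodes by (\ref{eq:identity}) without error.

\begin{lemma}\label{lem:private}
For every $x$, each of $\tau$ and $\rho$ is uniform on $\Omega=\{\pm1\}^v\times\prod_{s=1}^S(\F_p^{m_s})^v$.
\end{lemma}

\begin{proof}
The query $\rho$ is uniform by construction. Given $x$ and $\tau$, we recover $\alpha=x\circ u$, and then $B^{(1)},\dots,B^{(S)}$ in turn from (\ref{eq:Y}). So for fixed $x$ the map $\rho\mapsto\tau$ is a bijection of $\Omega$.
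\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use the same queries for all $L$ bit positions of the messages. Lemmas \ref{lem:identity} and \ref{lem:private} give correctness and privacy. Since $k\le2\log K$, Lemma \ref{lem:size} gives
\[
U=k\nu_S\le2^{d+1}\log K=2^{O(\log^2\lambda)}\log K .
\]
For each bit position the user downloads $1+r$ field elements of $2w$ bits each, where
\begin{equation}\label{eq:r}
r=\sum_{i\le v/\lambda}\binom vi\le(e\lambda)^{v/\lambda}\le(e\lambda)^{2w}\,K^{\log(e\lambda)/\lambda}.
\end{equation}
As $w=O(\log^2\lambda)$, the bound on $D/L$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:de}]
Fix $\lambda$ with $\log(e\lambda)/\lambda<\epsilon$. Then $p$, $S$ and all $m_s$ are constants, and $|\Omega|=K^{O(1)}$. The codes are found in polynomial time by Lemma \ref{lem:code}. Every function in Lemmas \ref{lem:stage} and \ref{lem:identity} has a domain of polynomial size, and the sum (\ref{eq:hhat}) has polynomially many terms. Decoding by exhaustive search takes polynomial time, and so does expanding a function of $u$ into monomials. Hence DB1 can tabulate $F_f$, and DB2 can tabulate $c_f$, in polynomial time.

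A query is then served by reading one table entry of $O(r)$ bits. The user needs only the public generator matrices, which have $O(\log^2K)$ bits. Forming the queries takes polylogarithmic time, and evaluating (\ref{eq:identity}) takes time $r(\log K)^{O(1)}=O(K^\epsilon)$.
\end{proof}

\section{Theorem \ref{thm:cap}: Achievability}\label{sec:ach2}
For $N=2$ there is nothing to prove, so let $N\ge3$. We move the inner product in (\ref{eq:identity}) from the user to the databases. We then align all undesired terms in a Reed--Solomon code, as is usual in high rate PIR (see, e.g., \cite{FIKW}). Here the code has dimension two.

Fix $\lambda$ so large that $\log(e\lambda)/\lambda<\delta$ and $p>N$, and regard the database indices as elements of $\F_p$. Write $\chi(u)=(u_T)_{|T|\le v/\lambda}\in\F_p^r$. First suppose that a message consists of $N-2$ symbols of $\F_p$, so that the data are functions $f_1,\dots,f_{N-2}$.

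Independently for each $i\in[N-2]$, the user generates queries $(\tau_i,\rho_i)$ for $x$ as in Section \ref{sec:ach}, with sign vector $u^{(i)}$, and draws a uniform $V_i\in\F_p^r$. Database $i$ receives $\tau_i$. Every database $n\ne i$ receives $\rho_i$ and $\chi(u^{(i)})+(n-i)V_i$. By Lemma \ref{lem:private}, and because $n-i\neq0$ in $\F_p$, the whole query to each database is uniform for every $x$. By (\ref{eq:r}), its length is at most $K^\delta$ for large $K$.

Define the polynomials
\[
P_i(t)=\big\langle\chi(u^{(i)})+(t-i)V_i,\ c_{f_i}(\rho_i)\big\rangle,\qquad P=\sum_{i=1}^{N-2}P_i ,
\]
which have degree at most one in $t$. A database $n\ne i$ can compute $-P_i(n)$. Database $i$ can compute $F_{f_i}(\tau_i)$, which equals $f_i(x)-P_i(i)$ by (\ref{eq:identity}). Each database returns the sum of these values over $i$, namely
\[
A_n=\begin{cases}f_n(x)-P(n),&n\le N-2,\\ -P(n),&n\in\{N-1,N\}.\end{cases}
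\]
The last two answers determine $P$, and the others then give the $N-2$ desired symbols.

A message of $L$ bits fits into $\lceil L/((N-2)\log p)\rceil$ groups of $N-2$ symbols. Use the same queries for every group, and send each database's symbols as one integer in binary. Then
\[
D\le N\Big(\frac L{N-2}+\log p+1\Big).
\]
Since $p$ is fixed and $L\to\infty$, this gives $\liminf R\ge1-2/N$. \qed

\section{Theorem \ref{thm:cap}: Converse}\label{sec:con}
At a rate above $1-2/N$, some two answers must rule out half of the values of the desired message. We show that this forces long queries, by the method that Kerenidis and de Wolf \cite{KdW} introduced for two-query codes, together with the entropy argument of Nayak \cite{Nay}.

We use two standard facts about positive semidefinite matrices of trace one \cite[Chapter 5]{Wat}. The entropy $H(\sigma)=-\mathrm{tr}(\sigma\log\sigma)$ lies between zero and the logarithm of the dimension. Also, with $\|\cdot\|_1$ denoting the trace norm, Pinsker's inequality gives
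\begin{equation}\label{eq:pinsker}
\mathrm{tr}\big(\sigma(\log\sigma-\log\sigma')\big)\ge\tfrac12\|\sigma-\sigma'\|_1^2 .
\end{equation}

\begin{lemma}\label{lem:conv}
Every PIR scheme with $N\ge2$ and $R>1-2/N$ satisfies $K\le2^{D+1}(U+D+1)$.
\end{lemma}

\begin{proof}
Number the databases so that $\ell_1,\ell_2$ are the two largest answer lengths. The other answers have total length at most $(1-2/N)D<L$, hence at most $L-1$. Given $\theta$, the user's randomness and the first two answers, list the decoder's outputs over all values of the other answers. This list has at most $2^{L-1}$ entries, and it contains $W_\theta$.

Let $\pi_\theta(q,q')$ be the joint distribution of the first two queries. By privacy, its marginals $p_1,p_2$ do not depend on $\theta$. Discard queries of probability zero. For $0\le\theta\le K$ define
\[
P_\theta(a,a'|q,q')=\Pr\big(A_1(q,W_{1:K})=a,\ A_2(q',W_{1:K})=a'\ \big|\ W_{1:\theta}\big).
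\]
Suppose the first two answers were computed from $W_{1:\theta-1}$ and independent copies of the remaining messages. The list would then be independent of $W_\theta$, and would contain it with probability at most $1/2$. So this experiment and the true one are at total variation distance at least $1/2$. That is,
\begin{equation}\label{eq:tv}
\E\sum_{q,q',a,a'}\pi_\theta(q,q')\,\big|P_\theta(a,a'|q,q')-P_{\theta-1}(a,a'|q,q')\big|\ge1 .
\end{equation}

Let $\psi$ be the unit vector indexed by triples $(n,q,a)$, $n\in\{1,2\}$, with entries
\[
\psi_{n,q,a}=\sqrt{p_n(q)/2}\;\one\big[A_n(q,W_{1:K})=a\big].
\]
Its dimension is at most $2^{U+D+1}$. Put $\sigma_\theta=\E[\psi\psi^{\mathsf T}\mid W_{1:\theta}]$. The entry of $\sigma_\theta$ in row $(1,q,a)$ and column $(2,q',a')$ is $\frac12\sqrt{p_1(q)p_2(q')}\,P_\theta(a,a'|q,q')$.

Let $G$ be the matrix with entries $G_{(q,a),(q',a')}=\pm\pi_\theta(q,q')/\sqrt{p_1(q)p_2(q')}$, where the signs are those of the differences in (\ref{eq:tv}). For unit vectors $y,y'$, the Cauchy--Schwarz inequality gives
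\[
|y^{\mathsf T}Gy'|^2\le\Big(\sum_{q,q',a,a'}\pi_\theta(q,q')\frac{y_{q,a}^2}{p_1(q)}\Big)\Big(\sum_{q,q',a,a'}\pi_\theta(q,q')\frac{(y'_{q',a'})^2}{p_2(q')}\Big)=2^{\ell_2}2^{\ell_1}\le2^D .
\]
Thus $\widetilde G=\left(\begin{smallmatrix}0&G\\G^{\mathsf T}&0\end{smallmatrix}\right)$ has operator norm at most $2^{D/2}$. The sum in (\ref{eq:tv}) equals $\mathrm{tr}(\widetilde G(\sigma_\theta-\sigma_{\theta-1}))$. Therefore $\E\|\sigma_\theta-\sigma_{\theta-1}\|_1\ge2^{-D/2}$.

Since $\E[\sigma_\theta\mid W_{1:\theta-1}]=\sigma_{\theta-1}$, inequality (\ref{eq:pinsker}) and Jensen's inequality give
\[
\E H(\sigma_{\theta-1})-\E H(\sigma_\theta)=\E\,\mathrm{tr}\big(\sigma_\theta(\log\sigma_\theta-\log\sigma_{\theta-1})\big)\ge2^{-D-1}.
\]
Summing over $\theta\in[K]$ yields $K2^{-D-1}\le H(\sigma_0)\le U+D+1$.
\end{proof}

\subsection*{Completing the Converse}
Let $N\ge3$. A rate above $1-2/N$ implies $D<3L=o(\log K)$, and Lemma \ref{lem:conv} then gives $U\ge K^{1-o(1)}$. This exceeds $K^\delta$ for large $K$, so the capacity is at most $1-2/N$.

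For $N=2$, the lemma applies to every scheme. With $U\le K^\delta$ it gives $D\ge(1-\delta-o(1))\log K$, so the rate tends to zero. \qed

\section{Discussion}\label{sec:disc}
\subsubsection*{Total Communication}
Theorem \ref{thm:main} does not improve the bound $2^{O((\log\log K)^2)}$ of \cite{BPP} on upload plus download. Whether two databases admit polylogarithmic total communication remains open. In our scheme each of $O(\log\lambda)$ stages lengthens the secret by a factor polynomial in $\lambda$, because the secret must be decodable from a $1/\lambda$ fraction of the coordinates. This is the source of the factor $2^{O(\log^2\lambda)}$.

\subsubsection*{Storage}
The storage in Corollary \ref{cor:de} is $K^{c(\epsilon)}$, where $c(\epsilon)=2^{O(\log^2(1/\epsilon))}$ as $\epsilon\to0$. Henzinger and Ragavan \cite{HR} obtain a very different point, with quasilinear storage and work $O(K^{0.82})$. We do not know whether storage $K^{1+\epsilon}$ and work $K^\epsilon$ are possible together for two databases.

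\subsubsection*{Message Length}
Theorem \ref{thm:main} holds for every $L$, and the rate in Section \ref{sec:ach2} is approached whenever $L\to\infty$. Only the converse needs short messages, since Lemma \ref{lem:conv} is vacuous once $D\ge\log K$. For longer messages and upload $K^\delta$, our results and \cite{SJ} place the limiting capacity between $1-2/N$ and $1-1/N$.

\section{Conclusion}\label{sec:conc}
Queries only a constant factor longer than an ordinary address suffice for perfectly private retrieval from two databases with download $K^\epsilon$. With polynomial storage, the work of the databases is equally small. The step that makes this possible is the use of an error correcting code inside the estimate computed by the first database, so that the distance of the code becomes a drop in polynomial degree. For short messages, the same construction shows that the capacity under any polynomially sublinear upload is asymptotically $1-2/N$.

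\end{document}
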